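\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}
\title{\textbf{Selberg's theorems in degree three,\\ up to simple zeros}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For a cuspidal $L$-function of degree three, we prove Selberg's zero density estimate with one extra term, which involves only simple zeros off the critical line. Unless a positive upper proportion of the zeros are simple, almost all zeros are arbitrarily close to the line, and at least two thirds lie on it. The density estimate holds in every degree $d$, with zeros of multiplicity at most $d/2$ in place of simple zeros.
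\end{abstract}

\tableofcontents

\section{Introduction and overview of the results}

Three theorems of Selberg (\cite{Se1}, \cite{Se2}, \cite{Se3}) describe the typical behaviour of the Riemann zeta-function near the critical line. First, a positive proportion of its zeros lie on the line. Secondly, the number of zeros up to height $T$ with real part at least $\sigma$ is $O(T^{1-c(\sigma-1/2)}\log T)$, which sharpens the theorem of Bohr and Landau (\cite{BL}) that almost all zeros are close to the line. Thirdly, $\log\zeta(1/2+it)$ obeys a central limit theorem. Levinson (\cite{Le}) obtained the proportion one third in the first theorem. It was recently raised above two thirds by an argument based on Montgomery's pair correlation (\cite{Mo}), found by Claude and presented by Alp\"oge and Furman (\cite{AF}, see also \cite{La}).

For $L$-functions of holomorphic cusp forms, the first theorem is due to Hafner (\cite{Ha}). Bernard (\cite{Be}) adapted Levinson's method and obtained $2.97\%$, which Andersen and Thorner (\cite{AT}) increased to $6.96\%$. The density estimate was proved by Luo (\cite{Lu}), and it implies the central limit theorem (\cite{Se3}, \cite{BH}). All these results rest on a mollified second moment.

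For a single cuspidal $L$-function of degree three, such as the symmetric square $L$-function of a form without complex multiplication, we know of no proof of any of the three theorems, or even of the Bohr--Landau theorem. The bound $T^{4/3+\varepsilon}$ of \cite{DLY} for the second moment is too large by a power of $T$, and the pair correlation is known on too short a range. Conrey, Kwan, Lin and Turnage-Butterbaugh (\cite{CKLT}) obtain a positive proportion of critical zeros after averaging over Dirichlet twists. The question of a positive proportion of simple zeros, which Bernard raises in degree two, is also open in degree three.

In this paper we show that the questions about the position of the zeros and about their multiplicity cannot both have a negative answer. Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_d$ over $\mathbb{Q}$ with unitary central character, where $d\geq2$. Let $N(T)$ be the number of non-trivial zeros $\rho=\beta+i\gamma$ of $L(s,\pi)$ with $0<\gamma\leq T$. Let $N_0(T)$ and $N(\sigma,T)$ count those with $\beta=1/2$ and with $\beta\geq\sigma$. These three counts include multiplicity. We put
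$$\cS=\{\rho:\ \beta>1/2\text{ and the multiplicity of }\rho\text{ is at most }d/2\}$$
and let $N_\cS(T)$ be the number of points of $\cS$ with $0<\gamma\leq T$. For $d=3$, the set $\cS$ consists of the simple zeros to the right of the critical line.

\begin{theorem}\label{th:density}
Let $0<\eta<1$. There exists $c>0$ such that, uniformly for $1/2<\sigma\leq1$ and $T\geq2$,
$$N(\sigma,T)\ll_{\pi,\eta}T^{1-c(\sigma-1/2)}\log T+\sum_{\substack{\rho\in\cS,\ 0<\gamma\leq2T\\ \beta-1/2>c(\sigma-1/2)}}\left(\frac{\beta-1/2}{\sigma-1/2}\right)^{\eta}.$$
\end{theorem}

\begin{corollary}\label{cor:littlewood}
For $T\geq2$ we have
$$\sum_{0<\gamma\leq T}\left|\beta-\tfrac12\right|\ll_\pi T+\sum_{\substack{\rho\in\cS\\ 0<\gamma\leq2T}}\left(\beta-\tfrac12\right).$$
\end{corollary}

The proof uses neither a moment of $L(s,\pi)$ nor the Ramanujan conjecture. Let $F$ be the $L$-function divided by its Euler product truncated at $T$, so that $F'$ is a Dirichlet series over $n>T$. If all zeros are multiple, then $F'^2/F$ is holomorphic and is a series over $n>T^2$. It therefore decays like $T^{-2\sigma}$ to the right of the critical line. In degree three, the functional equation only allows a large value of $F$ to decay like $T^{-3\sigma/2}$. A maximum principle turns this conflict into a bound for $F$, and a Blaschke product accounts for the simple zeros.

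The fact that the poles of $L'^2/L$ are the simple zeros of $L$ underlies the work of Conrey and Ghosh (\cite{CG}) and of Booker (\cite{Bo}) in degree two. Heath-Brown (\cite{HB}) played a gap in a Dirichlet series against the functional equation in his work on fractional moments. Corollary \ref{cor:littlewood} may be compared with Nevanlinna's second main theorem, and our use of subharmonic functions with the treatment of that theorem by Eremenko and Sodin (\cite{ES}).

\begin{remark}
The threshold $d/2$ is the limit of this argument. The function $(1+T^{\sigma_0-s})^m(1+T^{1-\sigma_0-s})^m$ has no frequency between $1$ and $T$ and satisfies a functional equation of conductor $T^{2m}$. For $\sigma_0>1/2$, all its zeros are off the line and have multiplicity $m$.
\end{remark}

\paragraph*{}In degree three, the two other theorems of Selberg can also fail only through simple zeros.

\begin{theorem}\label{th:line}
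Let $d=3$. Then
$$N_0(T)\geq\left(\tfrac23-o(1)\right)N(T)-10N_\cS(T).$$
Moreover, at least $\left(\frac23-\frac{2}{3\sqrt3}-o(1)\right)N(T)$ of the zeros counted by $N(T)$, that is more than $28\%$, are simple or lie on the critical line.
\end{theorem}

Theorem \ref{th:line} is an adaptation of the method of \cite{AF}. For zeros of $\zeta$ which are simple or critical, see \cite{CZ}.

\begin{theorem}\label{th:clt}
Let $d=3$ and suppose that $N_\cS(T)\ll T(\log T)^{1-\varepsilon_0}$ for some $\varepsilon_0>0$. If $t$ is uniformly distributed in $[T,2T]$, then the real and imaginary parts of
$$\frac{\log L(1/2+it,\pi)}{\sqrt{\frac12\log\log T}}$$
converge in distribution to independent standard normal variables as $T\to+\infty$.
\end{theorem}

Theorems \ref{th:density} and \ref{th:line} give at once the following alternative.

\begin{corollary}\label{cor:alternative}
Let $d=3$. At least one of the following statements holds.
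\begin{enumerate}
\item[(a)] There is $c>0$ such that, for arbitrarily large $T$, at least $cN(T)$ of the zeros counted by $N(T)$ are simple.
\item[(b)] We have $N(\sigma,T)=o(N(T))$ for every $\sigma>1/2$, and $\liminf N_0(T)/N(T)\geq2/3$.
\end{enumerate}
\end{corollary}

\begin{remark}
Both statements are expected to be true, and we fall short of proving either of them on its own. Our results show that in proving (b) one may disregard multiple zeros, and that in proving (a) one may assume (b).
\end{remark}

\paragraph*{Notations}
We write $s=\sigma+it$, $L(s)=L(s,\pi)$ and $\LL=\log T$, and we put $x_\rho=\beta-1/2$. A sum over $\cS$ counts each point once, while other sums over zeros include multiplicity. Implied constants, and the constants $C$, which may change from line to line, can depend on $\pi$ and $\eta$.

\section{Review on cuspidal $L$-functions}

The facts below can be found in \cite{IK} (chapter 5) and \cite{RS} (section 2). For $\sigma>1$,
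$$L(s)=\prod_p\prod_{i=1}^d\left(1-\frac{\alpha_i(p)}{p^s}\right)^{-1},\qquad-\frac{L'}{L}(s)=\sum_{n\geq2}\frac{\Lambda_\pi(n)}{n^s},$$
where $\Lambda_\pi(n)=\Lambda(n)a_\pi(n)$ and $a_\pi(p^j)=\sum_i\alpha_i(p)^j$. The function $L$ is entire, with polynomial growth in vertical strips. If $L_\infty(s)=q^{s/2}\prod_i\Gamma_{\mathbb R}(s+\mu_i)$ is the factor at infinity, the functional equation gives
\begin{equation}\label{eq:fe}
|L_\infty(s)L(s)|=|L_\infty(1-\bar s)L(1-\bar s)|.
\end{equation}
The non-trivial zeros lie in $0<\beta<1$ and are symmetric under $\rho\mapsto1-\bar\rho$. We have $N(T)\sim dT\LL/2\pi$, and there are $O(\log(2+|t|))$ non-trivial zeros with $|\gamma-t|\leq1$. For bounded $\sigma$ and large $t$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\Re\frac{L_\infty'}{L_\infty}(s)=\frac d2\log t+O(1).
\end{equation}
By \cite{LRS} and \cite{MS}, with $\vartheta=\frac12-\frac1{d^2+1}$,
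\begin{equation}\label{eq:lrs}
|\alpha_i(p)|\leq p^\vartheta,\qquad\Re\mu_i\geq-\vartheta.
\end{equation}

Apart from the ramified primes, $\sum\Lambda(n)|a_\pi(n)|^2n^{-s}$ is minus the logarithmic derivative of $L(s,\pi\times\tilde\pi)$. It is therefore asymptotic to $1/(s-1)$ as $s\to1^+$. Karamata's theorem and the inequality $\log n\leq2n^{x/2}/x$ then give
\begin{equation}\label{eq:rs}
\sum_{n\leq Y}\frac{\Lambda(n)|a_\pi(n)|^2}{n}\sim\log Y,\qquad\sum_{n\geq2}\frac{|\Lambda_\pi(n)|^2}{n^{1+x}}\ll\frac1{x^2}\quad(x>0).
\end{equation}
For $d=3$, Hypothesis H of \cite{RS} is proved in that paper. Together with (\ref{eq:lrs}) it gives
\begin{equation}\label{eq:H}
\sum_{j\geq2}\sum_p\frac{|a_\pi(p^j)|^2}{p^j}<+\infty.
\end{equation}

\section{Zeros away from the critical line}

We now prove theorem \ref{th:density}. We set
$$P(s)=\sum_{2\leq n\leq T}\frac{\Lambda_\pi(n)}{n^s\log n},\qquad F(s)=L(s)e^{-P(s)}.$$
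Let $0<\delta\leq1/2$ and $\Delta=\delta\LL$. We assume that $\Delta$ exceeds a large constant $\Delta_0(\pi,\eta)$, so that $T$ is large too. For $t_0$ in $J=[T/2,5T/2]$ we use the local coordinates
$$s=\tfrac12+it_0+z,\qquad z=x+iy,$$
and $s_0$ is the point with $z=\delta$. Since $\log F$ is a series over $n>T$, we have by (\ref{eq:lrs})
\begin{equation}\label{eq:gap}
|F(s)-1|+|F'(s)|\ll T^{2-x}\qquad(x\geq3).
\end{equation}

\begin{proposition}\label{pro:main}
There are a constant $c>0$ and a set $\cE\subset J$ with
\begin{equation}\label{eq:measure}
\meas\cE\ll T^{1-c\delta}+\frac1\LL\sum_{\substack{\rho\in\cS,\ x_\rho>c\delta\\ T/8\leq\gamma\leq4T}}\left(\frac{x_\rho}{\delta}\right)^\eta
\end{equation}
such that the following holds for each $t_0\in J\setminus\cE$.
\begin{enumerate}
\item[(i)] $|F(s)-1|\leq T^{-x/2}$ for $x\geq\max(\delta/2,|y|)$.
\item[(ii)] $\log|L(s)/L(s_0)|\leq C\LL(\delta+|z|)$ for $|z|\leq5$.
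\item[(iii)] For $\delta\leq r\leq2T$, the disc $|z|\leq r$ contains $O(r\LL)$ non-trivial zeros.
\end{enumerate}
\end{proposition}

Throughout this section we use the constants
$$m=\lfloor d/2\rfloor+1,\quad a=m-\frac14,\quad\varepsilon=\frac1{160m^2},\quad\kappa=\frac1{1+\eta},\quad\theta=\frac{\varepsilon^2}{2}\cos\frac{\kappa\pi}2.$$
Note that $a\geq d/2+1/4$ and $1/2<\kappa<1$. To localise near $t_0$ we introduce the function
$$\omega(z)=\varepsilon\Delta\,\Re\left((1+z/\delta)^\kappa\right),$$
which is positive and harmonic for $x\geq0$. With $r(z)=1+|z|/\delta$, it satisfies there
\begin{equation}\label{eq:omega}
1\leq\theta\Delta r(z)^\kappa\leq\varepsilon\omega(z),\qquad\omega(z)\leq\varepsilon\LL(\delta+|z|),\qquad|\nabla\omega(z)|\leq\varepsilon\LL.
\end{equation}

\subsection{The truncated Euler product}

\begin{lemma}\label{lem:primes}
There is a set $\cE_1\subset J$ of measure $O(Te^{-\theta\Delta/4})$ such that, for $t_0\in J\setminus\cE_1$,
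$$|P(s)-P(s_0)|\leq\varepsilon\omega(z)\qquad(x\geq\theta\delta).$$
\end{lemma}

\begin{proof}
Fix $\kappa'$ with $1/2<\kappa'<\kappa$, and let $\theta'>0$ be a small constant. We first show that outside such a set
\begin{equation}\label{eq:Pprime}
x|P'(s)|\ll\theta'\Delta r(z)^{\kappa'}\qquad(x\geq\theta\delta),
\end{equation}
with a constant independent of $\theta'$. By (\ref{eq:lrs}), the terms $n=p^j$ with $j>d^2+1$ contribute $O(1)$ to $x|P'(s)|$, so we may treat one exponent $j$ at a time.

Let $k_0$ be the power of two in $(\Delta/2,\Delta]$. For $k=1,2,4,\dots,k_0/2$, let $Q_k(s)$ be the sum of $\Lambda_\pi(p^j)p^{-js}$ over $T^{1/(2k)}<p^j\leq T^{1/k}$. Let $Q_{k_0}(s)$ be the sum over $p^j\leq T^{1/k_0}$. Each $Q_k^k$ has length at most $T$. The mean value theorem (\cite{MV}) gives, uniformly in $y$,
$$\frac1T\int_J|xQ_k(s)|^{2k}dt_0\ll k!\left(x^2\sum_p\frac{|\Lambda_\pi(p^j)|^2}{p^{j(1+2x)}}\right)^k,$$
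where $p^j$ runs over the range of $Q_k$. By (\ref{eq:rs}) this is at most $(Ck)^kT^{-x/2}$ if $k<k_0$, and at most $(Ck)^k$ if $k=k_0$.

The measure $r(z)^{-2\kappa'}x^{-2}dx\,dy$ has mass $O(1)$ on $x\geq\theta\delta/2$, because $2\kappa'>1$. Hence the mean value over $J$ of
$$I_k(t_0)=\iint_{x\geq\theta\delta/2}|xQ_k(s)|^{2k}r(z)^{-2\kappa'}\frac{dx\,dy}{x^2}$$
is at most $(Ck)^ke^{-\theta\Delta/4}$ if $k<k_0$, and at most $(Ck)^k$ if $k=k_0$. Let $\cE_1$ be the set where $I_k^{1/(2k)}>\theta'\Delta\sqrt{k/k_0}$ for some $j$ and $k$. As $Ck_0/(\theta'\Delta)^2\leq1/e$ for large $\Delta$, Markov's inequality gives
$$\meas\cE_1\ll T\sum_{k<k_0}e^{-k-\theta\Delta/4}+Te^{-k_0}\ll Te^{-\theta\Delta/4}.$$
The sub-mean value property on the disc of centre $z$ and radius $x/2$ gives $x|Q_k(s)|\ll r(z)^{\kappa'}I_k^{1/(2k)}$ for $x\geq\theta\delta$. Summing over $k$, we obtain (\ref{eq:Pprime}).

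Now integrate $P'$ along the polygonal path with vertices $\delta$, $\delta r(z)$, $\delta r(z)+iy$ and $z$. On this path $r(\zeta)\leq3r(z)$, and $\int|d\zeta|/\Re\zeta\leq1+2\log(r(z)/\theta)$. Thus $|P(s)-P(s_0)|\ll\theta'\Delta r(z)^\kappa$. The lemma follows from (\ref{eq:omega}) if $\theta'$ is small enough.
\end{proof}

\subsection{A maximum principle}

In this part we fix $t_0\in J\setminus\cE_1$ and put $u(s)=\log|L(s)|-\Re P(s_0)$. By lemma \ref{lem:primes}, $u$ differs from $\log|F|$ by at most $\varepsilon\omega$ when $x\geq\theta\delta$. We consider
$$\varphi=u+a\LL x-\omega\qquad\text{on}\qquad\cD=\{0\leq x\leq\theta\delta\}\cup\{x\geq\theta\delta,\ |F(s)|\geq e\}.$$
The set $\cD$ is closed, and by (\ref{eq:gap}) it lies in $x\leq3$. Lemma \ref{lem:primes} at $z=3$ gives $P(s_0)\ll\LL$, so $u\leq C\log(T+|y|)$ on $\cD$. Since $\omega\gg|y|^\kappa$, we have $\varphi<0$ on $\cD$ for $|y|\geq T/4$. Therefore
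$$M=\max\left(\Delta/10,\ \sup_\cD\varphi\right)$$
is finite. Treating the points inside and outside $\cD$ separately, we get
\begin{align}
\log|F(s)|&\leq\max\left(1,\ M+(1+\varepsilon)\omega(z)-a\LL x\right)&&(x\geq\theta\delta),\label{eq:Fbound}\\
u(s)&\leq M+\omega(z)&&(x\geq0).\label{eq:ubound}
\end{align}
We shall see that $M=\Delta/10$ unless many points of $\cS$ lie nearby. These points enter through
$$U(s)=\sum_{\substack{\rho\in\cS\\ x_\rho>\theta\delta}}\log\left|\frac{s-1+\bar\rho}{s-\rho}\right|,\qquad G(s)=\sum_{\substack{\rho\in\cS\\ x_\rho>\theta\delta}}\frac{x_\rho}{|s-1+\bar\rho|^2}.$$
Both series have non-negative terms for $x\geq0$, and they converge locally uniformly away from $\cS$.

\subsubsection{The derivative of $F$}

\begin{lemma}\label{lem:derivative}
If $x\geq2\theta\delta$ and $F(s)\neq0$, then
$$\log|F'(s)|\leq\left(1-\frac1m\right)\log|F(s)|+U(s)+\frac{M+(1+2\varepsilon)\omega(z)}{m}-\LL x+2\theta\Delta+\log\frac C\delta.$$
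\end{lemma}

\begin{proof}
Let $V=\log|F'|-(1-1/m)\log|F|-U$. Near a zero $\rho$ of multiplicity $k$ with $x_\rho>\theta\delta$, the coefficient of $\log|s-\rho|$ in $V$ is $k/m-1$ if $k\geq m$, and $k/m$ if $k<m$. It is non-negative in both cases, so $V$ extends to a subharmonic function on $x>\theta\delta$.

Since $U\geq0$, we have away from the zeros of $F$
$$e^{2V}\leq|F'|^2|F|^{2/m-2}=\frac{m^2}4\nabla^2|F|^{2/m}.$$
Let $x\geq2\theta\delta$, and let $D$ be the disc of centre $z$ and radius $\theta\delta$. The function $|F|^{2/m}$ is subharmonic. Testing its Laplacian against a smooth cut-off, we see that the integral of $e^{2V}$ over the concentric disc of half the radius is $O(\sup_D|F|^{2/m})$. As $e^{2V}$ is subharmonic, it follows that $e^{V(s)}\ll\delta^{-1}\sup_D|F|^{1/m}$. By (\ref{eq:Fbound}) and (\ref{eq:omega}), $\log|F|\leq M+(1+2\varepsilon)\omega(z)$ on $D$. Hence the subharmonic function
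$$V_1=V-\frac{M+(1+2\varepsilon)\omega}{m}-\log\frac C\delta$$
is non-positive for $x\geq2\theta\delta$.

By (\ref{eq:gap}), $V_1+\LL x$ is bounded above in this half-plane. On the boundary it is at most $2\theta\Delta$. By the Phragm\'en--Lindel\"of principle, it is at most $2\theta\Delta$ throughout the half-plane.
\end{proof}

\subsubsection{Location of the maximum}

\begin{lemma}\label{lem:max}
There are constants $c_0,C_1>0$ with the following property. If $M>\Delta/10$, then $G(s)>c_0\LL$ at some point satisfying
\begin{equation}\label{eq:region}
x\geq\frac{\delta}{10m},\qquad|y|\leq\min\left(\frac T4,\ C_1\delta\left(\frac x\delta\right)^{1+\eta}\right).
\end{equation}
\end{lemma}

\begin{proof}
If $M>\Delta/10$, then $\varphi$ takes the value $M$ at a point $s_1$ of $\cD$, with coordinate $z_1=x_1+iy_1$ and $|y_1|<T/4$. In particular $L(s_1)\neq0$.

The point $s_1$ is not interior to $\cD$. Otherwise $\varphi$, which is harmonic near $s_1$, would be constant there, and hence for all $x>0$ by analytic continuation. This is false because $\varphi\to+\infty$ along the real $z$-axis. Nor can we have $x_1=0$. Indeed, on the critical line $\Re L'/L=-\Re L_\infty'/L_\infty$ by (\ref{eq:fe}), so (\ref{eq:stirling}) and (\ref{eq:omega}) would give
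$$\frac{\partial\varphi}{\partial x}(s_1)\geq\left(a-\frac d2-\varepsilon\right)\LL-O(1)>0.$$

Thus $x_1\geq\theta\delta$ and $|F(s_1)|\leq e$. It follows that $u(s_1)\leq2\varepsilon\omega(z_1)$, and so
\begin{equation}\label{eq:key}
M+(1-2\varepsilon)\omega(z_1)\leq a\LL x_1.
\end{equation}
This gives $x_1\geq\delta/(10m)>\theta\delta$, which forces $|F(s_1)|=e$. It also gives $(|y_1|/\delta)^\kappa\ll x_1/\delta$. For a suitable $C_1$, the whole horizontal half-line to the right of $s_1$ therefore lies in the region (\ref{eq:region}).

Let $s_2$ be a point of this half-line, with coordinate $z_2=x_2+iy_1$, and let $D$ be the disc $|z-z_2|\leq\varepsilon x_2$. On $D$ we have $x\geq(1-\varepsilon)x_2\geq2\theta\delta$ and $\omega(z)\leq\omega(z_1)+2\varepsilon\LL x_2$. By (\ref{eq:key}) and then (\ref{eq:Fbound}),
$$M+(1+2\varepsilon)\omega(z)\leq(a+8m\varepsilon)\LL x_2,\qquad\log|F(s)|\leq9m\varepsilon\LL x_2.$$
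Since $\LL x_2\geq\Delta/(10m)$ is large, both $2\theta\Delta$ and $\log(Cx_2/\delta)$ are at most $\varepsilon\LL x_2$. Lemma \ref{lem:derivative} now gives, almost everywhere on $D$,
\begin{equation}\label{eq:disc}
\log(x_2|F'(s)|)\leq\left(\frac am-1+11\varepsilon+9m\varepsilon\right)\LL x_2+U(s)\leq-\frac{\LL x_2}{8m}+U(s).
\end{equation}

The mean value of $U$ over $D$ is $O(x_2G(s_2))$. To see this, write the term of $U$ attached to $\rho$ as $\frac12\log(1+4xx_\rho/|s-\rho|^2)$. If $|s_2-\rho|\geq x_2/2$, then $|s-\rho|\asymp|s_2-1+\bar\rho|$ on $D$, and the term is $O(x_2x_\rho/|s_2-1+\bar\rho|^2)$. If $|s_2-\rho|<x_2/2$, its mean value is $O(1)$, while $x_2x_\rho/|s_2-1+\bar\rho|^2\asymp1$.

Suppose that $G\leq c_0\LL$ on the whole half-line, with $c_0$ small. Averaging (\ref{eq:disc}) over $D$ and using the subharmonicity of $\log|F'|$, we get $x_2|F'(s_2)|\leq e^{-\LL x_2/(16m)}$. As $F$ tends to $1$ along the half-line,
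$$|F(s_1)-1|\leq\int_{\Delta/(10m)}^{+\infty}e^{-v/(16m)}\frac{dv}v<1.$$
This contradicts $|F(s_1)|=e$.
\end{proof}

\subsection{Proof of proposition \ref{pro:main}}

Let $\cE_2$ be the set of $t_0\in J$ for which $G>c_0\LL$ somewhere in the region (\ref{eq:region}), and let $\cE=\cE_1\cup\cE_2$. We first bound the measure of $\cE_2$.

Let $G_0$ be the part of $G$ with $T/8\leq\gamma\leq4T$. The other zeros contribute $O(\LL/T)$ in the region (\ref{eq:region}). Suppose that $G(s)>c_0\LL$ at a point of this region with $\xi\leq x<2\xi$, where $\xi=2^j\delta/(10m)$ and $j\geq0$. Then $G_0(1/2+\xi+it')\gg\LL$ whenever $|t'-t|\leq\xi$. With $h=C\xi(\xi/\delta)^\eta$, we deduce
$$\int_{t_0-h}^{t_0+h}G_0(\tfrac12+\xi+it')\,dt'\gg\xi\LL.$$
We integrate over $t_0$. The term of $G_0$ attached to $\rho$ has integral $\pi x_\rho/(\xi+x_\rho)$ over the vertical line, so
$$\meas\cE_2\ll\frac1\LL\sum_\rho\sum_\xi\left(\frac\xi\delta\right)^\eta\frac{x_\rho}{\xi+x_\rho}\ll\frac1\LL\sum_\rho\left(\frac{x_\rho}\delta\right)^\eta,$$
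where $\rho$ runs over the zeros occurring in $G_0$. Together with lemma \ref{lem:primes}, this proves (\ref{eq:measure}) with $c=\theta/4$.

Now let $t_0\in J\setminus\cE$, so that $M=\Delta/10$ by lemma \ref{lem:max}. The subharmonic function $\log|F-1|+\LL x-(1+\varepsilon)\omega$ is bounded above for $x\geq\theta\delta$, by (\ref{eq:gap}) and (\ref{eq:Fbound}). On the line $x=\theta\delta$ it is at most $\log2+\Delta/10+\theta\Delta$, so the same bound holds in the half-plane. For $x\geq\max(\delta/2,|y|)$ we have $\Delta\leq2\LL x$ and $\omega\leq4\varepsilon\LL x$. This gives (i).

By (i), $u(s_0)=\log|F(s_0)|=O(1)$. For $x\geq0$, (ii) follows from (\ref{eq:ubound}) and (\ref{eq:omega}). It extends to $x<0$ by (\ref{eq:fe}) and (\ref{eq:stirling}). For $r\leq1$, (iii) follows from (ii) and Jensen's formula on the disc of centre $s_0$ and radius $4r$. For $r>1$ it follows from the bound for the number of zeros in a unit interval. \qed

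\subsection{Proof of theorem \ref{th:density}}

Let $\sigma=1/2+\delta$. We claim that the number of zeros with $x_\rho\geq\delta$ and $T\leq\gamma\leq2T$ is bounded by a constant times $\LL$ times the right-hand side of (\ref{eq:measure}). If $\Delta\leq\Delta_0$, or if $\meas\cE\geq T/2$, this follows from $N(2T)\ll T\LL$.

Otherwise, for each of these zeros let $r_\rho$ be the distance from $\gamma$ to $J\setminus\cE$. Then $r_\rho\leq T/4$, and the interval $I_\rho=(\gamma-r_\rho,\gamma+r_\rho)$ lies in $\cE$. Part (i) of proposition \ref{pro:main} shows that $r_\rho\geq x_\rho\geq\delta$.

Taking the longest intervals first, we select disjoint intervals $I_\nu$, of radii $r_\nu$, such that every $I_\rho$ meets some $I_\nu$ with $r_\nu\geq r_\rho$. Choose $t_\nu\in J\setminus\cE$ within $2r_\nu$ of the centre of $I_\nu$. Then each of our zeros satisfies $|\rho-1/2-it_\nu|\leq5r_\nu$ for some $\nu$. By (iii), their number is
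$$\ll\LL\sum_\nu r_\nu\ll\LL\meas\cE,$$
which proves the claim. Replacing $T$ by $T/2,T/4,\dots$ and summing, we obtain the theorem, since each point of $\cS$ is counted $O(1)$ times. \qed

\paragraph*{}To deduce corollary \ref{cor:littlewood}, take $\eta=1/2$ and integrate over $0<\delta\leq1/2$. The left-hand side gives half of $\sum|\beta-1/2|$. On the right-hand side, $\int T^{1-c\delta}\LL\,d\delta\ll T$ and $\int_0^{x_\rho/c}(x_\rho/\delta)^{1/2}d\delta\ll x_\rho$.

\section{Effective proportion of zeros on the critical line}

In this section $d=3$, and we prove theorem \ref{th:line}. Let $n(T)$ be the number of distinct zeros with $\beta>1/2$ and $0<\gamma\leq T$.

\begin{proposition}\label{pro:inertia}
For real numbers $0<b_1<b_2$, we have
$$N(T)-N_0(T)\leq b_2\,n(T)+\left(\frac{(3-b_1)^2+1/3}{12(b_2-b_1)}+o(1)\right)N(T).$$
\end{proposition}

\subsection{A matrix attached to the zeros}

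As in \cite{AF}, we restrict Weil's quadratic form to a space of finite dimension. Fix a small $\epsilon>0$. Let $\phi$ be a smooth even function supported in $[-1/2,1/2]$, with $0\leq\phi\leq1$ and $\phi(v)=1$ for $|v|\leq1/2-\epsilon$. For $j\in\mathbb Z$ we put
$$\tau_j=\frac{2\pi j}\LL,\qquad f_j(w)=\int\phi(v)e^{i\LL(w-\tau_j)v}dv.$$
For $|\Im w|\leq1/2$ and every $A$, we have $f_j(w)\ll_{A,\phi}T^{1/4}(1+|w-\tau_j|)^{-A}$. Parseval's formula gives
\begin{equation}\label{eq:parseval}
\sum_{j\in\mathbb Z}f_j(w)f_j(w')=g(w-w'),\qquad g(w)=\int\phi(v)^2e^{i\LL wv}dv,
\end{equation}
and also $\sum_j|f_j(w)|^2\leq T^{1/2}$ for $|\Im w|\leq1/2$.

There are $K\sim T\LL/2\pi$ indices $j$ with $T\leq\tau_j\leq2T$. Let $v_\rho$ be the column vector of the $f_j((\rho-1/2)/i)$ for these indices, and let
$$W=\sum_\rho v_\rho v_\rho^{\mathsf T}.$$
This matrix is real and symmetric, because $v_{1-\bar\rho}=\overline{v_\rho}$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm.

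\begin{lemma}\label{lem:HS}
For a fixed real number $b$ and large $T$,
$$\|W-bI\|^2\leq\left((3-b)^2+\tfrac13+O_b(\sqrt\epsilon)\right)K.$$
\end{lemma}

\begin{proof}
The function $f_jf_k$ has exponential type at most $\LL$. The explicit formula (\cite{RS}, proposition 2.1) therefore gives $W=W_0+W_1$, where $W_i$ has entries $\int f_jf_k\nu_i\,dt$ and
$$\nu_0(t)=\frac1\pi\Re\frac{L_\infty'}{L_\infty}(\tfrac12+it),\qquad\nu_1(t)=-\frac1\pi\Re\sum_{n\leq T}\frac{\Lambda_\pi(n)}{n^{1/2+it}}.$$
By (\ref{eq:stirling}), $\nu_0=3\LL/2\pi+O(1)$ on $J$, and the $f_j$ are negligible outside $J$. By Plancherel's formula, $W_0$ is, up to an error of operator norm $O(1/\LL)$, the matrix with entries $3\int\phi(v)^2e^{2\pi i(j-k)v}dv$. Hence $\|W_0-3I\|^2\leq(18\epsilon+o(1))K$. It remains to prove that $\tr W_1=o(K)$ and $\|W_1\|^2\leq(1/3+o(1))K$.

By (\ref{eq:rs}) we have $\sum_{n\leq T}|\Lambda_\pi(n)|/\sqrt n\ll T^{1/2}\LL$. Now
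$$\tr W_1=-\frac2\LL\Re\sum_{n\leq T}\frac{\Lambda_\pi(n)}{\sqrt n}(\phi*\phi)\left(\frac{\log n}\LL\right)\sum_{T\leq\tau_j\leq2T}n^{-i\tau_j}.$$
The inner sum is geometric, and $0\leq(\phi*\phi)(v)\leq1-v$ on $[0,1]$. The product of the last two factors is thus $O(\LL)$, and $\tr W_1\ll T^{1/2}\LL$.

In the entries of $W_1$ we may restrict the integration to $I_T=[T-T^{1/4},2T+T^{1/4}]$ with a negligible error. We then extend the sum of their squares to all $j,k\in\mathbb Z$. By (\ref{eq:parseval}),
$$\|W_1\|^2\leq\int_{I_T}\int_{I_T}g(t-t')^2\nu_1(t)\nu_1(t')\,dt'\,dt+O(1).$$
Extending the integral over $t'$ to the real line costs $O_\phi(T)$, because $\nu_1^2\ll T\LL^2$ and $\int g(w)^2|w|\,dw\ll_\phi\LL^{-2}$. Convolution with $g^2$ multiplies $n^{-it}$ by $(2\pi/\LL)\psi(\log n/\LL)$, where $\psi=\phi^2*\phi^2$ satisfies $0\leq\psi(v)\leq1-v$ on $[0,1]$. The mean value theorem (\cite{MV}) now gives
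$$\|W_1\|^2\leq\frac{(1+o(1))T}{\pi\LL}\sum_{n\leq T}\frac{|\Lambda_\pi(n)|^2}n\left(1-\frac{\log n}\LL\right)+O_\phi\left(T+\frac1\LL\sum_{n\leq T}|\Lambda_\pi(n)|^2\right).$$
We use $|\Lambda_\pi(n)|^2\leq\Lambda(n)|a_\pi(n)|^2\log n$ and partial summation in (\ref{eq:rs}). The first sum is at most $(1/6+o(1))\LL^2$, and the second is $o(T\LL^2)$. This proves the lemma.
\end{proof}

\subsection{Proof of proposition \ref{pro:inertia} and theorem \ref{th:line}}

Call a zero interior if $T+T^{1/4}\leq\gamma\leq2T-T^{1/4}$. We write $W=B_0+B+E$, where $B_0$ comes from the interior zeros on the critical line and $B$ from the interior zeros off it. There are $O(T^{1/4}\LL)$ zeros within $T^{1/4}$ of the heights $T$ and $2T$, and the remaining zeros in $E$ are negligible. So $E$ has trace norm $O(T^{3/4}\LL)$. The matrix $B_0$ is positive semi-definite.

Let $N'$ be the number of zeros off the line with $T<\gamma\leq2T$, and let $n'=n(2T)-n(T)$. By (\ref{eq:parseval}), $v_\rho^{\mathsf T}v_\rho=g(0)+O(1/T)$ for interior zeros. Hence $\tr B\geq(1-2\epsilon)N'-o(K)$. A pair $\rho$, $1-\bar\rho$ contributes to $B$ a positive multiple of
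$$(\Re v_\rho)(\Re v_\rho)^{\mathsf T}-(\Im v_\rho)(\Im v_\rho)^{\mathsf T},$$
so $B$ has at most $n'$ positive eigenvalues. Let $\Pi$ be the orthogonal projection onto the span of the corresponding eigenvectors, and let $\lambda_1,\dots,\lambda_K$ be the eigenvalues of $W$. Then
$$\tr B\leq\tr(B\Pi)\leq\tr(W\Pi)+o(K)\leq b_2n'+\sum_i\max(\lambda_i-b_2,0)+o(K).$$
For every real $\lambda$ we have $\max(\lambda-b_2,0)\leq(\lambda-b_1)^2/(4(b_2-b_1))$. We apply lemma \ref{lem:HS} and recall that $3K\sim N(2T)-N(T)$. Summing over dyadic intervals and letting $\epsilon$ tend to $0$, we obtain proposition \ref{pro:inertia}.

A multiple zero with $\beta>1/2$ accounts, with its mirror image, for at least four zeros off the line. A simple one accounts for two. Therefore
\begin{equation}\label{eq:count}
4n(T)\leq N(T)-N_0(T)+2N_\cS(T).
\end{equation}
With $b_1=8/3$ and $b_2=10/3$, proposition \ref{pro:inertia} and (\ref{eq:count}) give
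$$N-N_0\leq\tfrac56(N-N_0)+\tfrac53N_\cS+\left(\tfrac1{18}+o(1)\right)N,$$
which is the first assertion of theorem \ref{th:line}. With $b_1=2-2/\sqrt3$ and $b_2=2$, they give
$$N-N_0-2N_\cS\leq\left(\frac13+\frac2{3\sqrt3}+o(1)\right)N.$$
The left-hand side counts the zeros which are neither simple nor critical, so this is the second assertion. \qed

\section{Central limit theorem}

Finally we prove theorem \ref{th:clt}. As usual, when $t$ is not the ordinate of a zero, $\log L(1/2+it)$ is defined by continuous variation along the horizontal half-line. We take $\Delta=(\log\LL)^{1/4}$, $\delta=\Delta/\LL$ and $0<\eta<\min(\varepsilon_0,1)$.

\subsection{Approximation by the truncated Euler product}

\begin{lemma}\label{lem:approx}
If $t_0\in J\setminus\cE$ is not the ordinate of a zero, then
$$\log L(\tfrac12+it_0)=P(s_0)+O\Bigg(\Delta+\sum_{|\gamma-t_0|\leq2\delta}\log\frac{2\delta}{|\gamma-t_0|}\Bigg).$$
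\end{lemma}

\begin{proof}
Part (i) of proposition \ref{pro:main} gives $\log L(s_0)=P(s_0)+O(1)$. By part (ii) and Landau's lemma (\cite{Ti}, section 3.9, lemma $\alpha$),
$$\frac{L'}L(s)=\sum_{|\rho-s_0|\leq2\delta}\frac1{s-\rho}+O(\LL)\qquad(|s-s_0|\leq\delta).$$
By (iii) the sum has $O(\Delta)$ terms, and by (i) each of these zeros satisfies $|\rho-s_0|\geq\delta/4$. It remains to integrate from $s_0$ to $1/2+it_0$.
\end{proof}

By (\ref{eq:measure}) and the hypothesis of the theorem,
$$\meas\cE\ll Te^{-c\Delta}+\LL^{\eta-1}N_\cS(4T)=o(T).$$
The error term in lemma \ref{lem:approx} has mean value $O(\Delta)$ over $[T,2T]$, and $\Delta=o(\sqrt{\log\LL})$. It is therefore enough to prove the theorem with $P(1/2+\delta+it)$ in place of $\log L(1/2+it)$.

\subsection{The sum over primes}

Let $Y=e^{1/\delta}=T^{1/\Delta}$ and $S(t)=\sum_{p\leq Y}a_\pi(p)p^{-1/2-it}$. By the mean value theorem, the mean square of $P(1/2+\delta+it)-S(t)$ over $[T,2T]$ is
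$$\ll\delta^2\sum_{n>Y}\frac{|\Lambda_\pi(n)|^2}{n^{1+2\delta}}+\sum_{j\geq2}\sum_p\frac{|a_\pi(p^j)|^2}{p^j}+\delta^2\sum_{p\leq Y}\frac{|\Lambda_\pi(p)|^2}p,$$
which is $O(1)$ by (\ref{eq:rs}) and (\ref{eq:H}). The same two estimates give
$$\sum_{p\leq Y}\frac{|a_\pi(p)|^2}p\sim\log\log Y\sim\log\LL.$$

Let the $X_p$ be independent and uniformly distributed on the unit circle. Since $Y=T^{o(1)}$, for fixed $k$ and $\ell$ the mean value of $S^k\bar S^\ell$ over $[T,2T]$ differs by $o(1)$ from the corresponding moment of $\sum_{p\leq Y}a_\pi(p)p^{-1/2}X_p$. The terms of this sum are independent, invariant under rotation, and bounded by (\ref{eq:lrs}). After division by $\sqrt{\frac12\log\LL}$, its moments therefore converge to those of a complex variable whose real and imaginary parts are independent standard normal variables. Theorem \ref{th:clt} follows by the method of moments. \qed

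\end{document}
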